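# Polynomial Volume Growth via Kantorovich Lifting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study graphs of non-negative Ollivier–Ricci curvature, that is, graphs whose random walk is nonexpansive for the Wasserstein lifting of the distribution functor. It has been an open question whether such graphs have polynomial volume growth when their degree is bounded.

We show that they do: if the maximum degree is $\Delta$, every ball of radius $r$ has at most $\binom{r+2\Delta-1}{2\Delta-1}$ vertices. The proof replaces couplings by test functions, which yield a bounded potential on sets of vertices. It does not need reversibility, and it gives a volume bound for every lower bound on the curvature. Hypercubes attain this bound.

For simple random walks with $\Delta\ge3$ we then lower the exponent to $\Delta-2$, and to the optimal value $\lfloor\Delta/2\rfloor$ if there are no cycles of length $3$ or $5$. We also show that non-negatively curved expanders on $n$ vertices need degree $\Omega(\log n)$, which is optimal.

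**Keywords:** Ollivier–Ricci curvature, volume growth, functor lifting, coalgebra

## 1 Introduction

A distance between the states of a probabilistic system induces a distance between their successor distributions. Comparing the two tells us whether a transition brings states together or drives them apart. In concurrency theory this comparison leads to behavioral metrics. In geometry it leads to Ollivier's curvature [Oll09]: a Markov chain is non-negatively curved if a transition does not increase distances.

On a complete Riemannian manifold with non-negative Ricci curvature, balls grow at most as fast as in Euclidean space. Ollivier asked for a discrete counterpart of this volume comparison [Oll10]. Its most basic form is whether non-negatively curved graphs of bounded degree grow polynomially. Salez [Sal22] proved that such graphs cannot be expanders, and Hutchcroft and Münch [HM25] proved a subexponential bound, but these results leave polynomial growth open.

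Our aim is to settle this problem and some of its quantitative versions.

- *Does non-negative curvature force polynomial growth?* Yes, at every vertex and every radius, with an exponent linear in the degree (Corollary 4.4).
- *Is there a comparison theorem for other curvature bounds?* One binomial coefficient bounds the size of spheres for positive, zero and negative curvature (Theorem 4.3). It is exact for hypercubes.
- *What is the right exponent?* For simple random walks on graphs without triangles and pentagons, it is that of the integer lattice of the same degree (Theorem 5.5). For other graphs we determine it within a factor of two.
- *How sparse can a non-negatively curved expander be?* Its degree must be at least logarithmic in the number of vertices (Corollary 7.1).

We phrase our argument in the language of Baldan, Bonchi, Kerstan and König [BBKK14]. They lift a metric through a functor in two ways, by minimizing over couplings (Wasserstein) and by maximizing over nonexpansive test functions (Kantorovich). The second lifting is bounded by the first, and both rest on an evaluation function. Curvature is a hypothesis on the Wasserstein side. We work on the Kantorovich side, with test functions that combine the expected value and the maximum, which also appear among their evaluation functions.

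The argument can be pictured as follows. A guide leads a group of travelers, each with a different destination at distance $r$. At every crossing the guide proposes a road that suits at least one of them. Those who get closer to their destination take it, and the others wait for a new proposal. A destination is determined by its traveler's sequence of acceptances and refusals. In a tree, a traveler may refuse at every crossing. Under non-negative curvature, we find a bounded potential that never increases along an accepted road and drops with every refusal. Hence nobody refuses more than $2\Delta-2$ times, and there are only polynomially many destinations.

Proofs are collected in Appendix P.

## 2 Preliminaries, Notation & Curvature

Throughout, $G=(V,E)$ is a connected, locally finite, simple graph with at least two vertices and path metric $d$. We write $x\sim y$ for adjacency, and $B(x,r)$ and $S(x,r)$ for the ball and the sphere of radius $r$ around $x$. A function $g\colon V\to\mathbb R$ is *nonexpansive* if $|g(x)-g(y)|\le d(x,y)$ for all $x,y$. Logarithms are natural.

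Let $\mathcal DV$ be the set of finitely supported probability distributions on $V$. We evaluate $P\in\mathcal DV$ on a function $g$ by the expected value $P[g]=\sum_zP(z)g(z)$.

**Definition 2.1 (Walk).** A *walk* on $G$ is a coalgebra $\alpha\colon V\to\mathcal DV$ such that $\alpha(x)$ is supported in $B(x,1)$ and
$$p:=\inf_{x\sim y}\alpha(x)(y)>0 .$$
We put $\theta:=\sup_x\big(1-\alpha(x)(x)\big)$ and call $N:=\theta/p$ the *degree* of the walk. The walk is *isotropic* if each $\alpha(x)$ gives the same probability to all neighbors of $x$.

Every vertex has at most $N$ neighbors. If $G$ has maximum degree $\Delta$, the *lazy simple random walk* stays put with probability $1/2$ and otherwise moves to a uniformly chosen neighbor. It is isotropic, with $\theta=1/2$, $p=1/(2\Delta)$ and $N=\Delta$. Any other holding probability in $[0,1)$ also gives $N=\Delta$. So does the walk that crosses each incident edge with probability $1/(2\Delta)$, which corresponds to the unnormalized Laplacian.

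**Definition 2.2 (Wasserstein & Kantorovich Lifting).** For $P,Q\in\mathcal DV$ let
$$d^{\downarrow}(P,Q)=\min_{\gamma}\sum_{z,z'}\gamma(z,z')\,d(z,z'),\qquad d^{\uparrow}(P,Q)=\sup_g\big|P[g]-Q[g]\big| ,$$
where $\gamma$ ranges over the couplings of $P$ and $Q$, and $g$ over the nonexpansive functions.

The two liftings coincide by Kantorovich–Rubinstein duality. We only need $d^\uparrow\le d^\downarrow$, which follows by averaging $|g(z)-g(z')|\le d(z,z')$ over a coupling.

**Definition 2.3 (Curvature [Oll09]).** A walk has *curvature at least* $\kappa\in\mathbb R$ if $d^\downarrow(\alpha(x),\alpha(y))\le1-\kappa$ for all $x\sim y$.

By the triangle inequality, the case $\kappa=0$ says that $\alpha\colon(V,d)\to(\mathcal DV,d^\downarrow)$ is nonexpansive. In other words, $\alpha$ is a coalgebra for the lifted functor. Two examples will serve to test our bounds.

**Example 2.4 (Lattices).** On $\mathbb Z^D$, couple two lazy simple random walks by giving them the same increment. Their distance does not change, so the curvature is at least $0$. The same holds for every Cayley graph of an abelian group.

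**Example 2.5 (Hypercubes).** On $\{0,1\}^\Delta$, a lazy step overwrites a random coordinate with a random bit. If two adjacent walkers use the same coordinate and the same bit, they meet with probability $1/\Delta$ and otherwise stay adjacent. So the curvature is at least $1/\Delta$.

## 3 Testing Sets of Targets à la Kantorovich

From now on $\alpha$ is a walk of curvature at least $\kappa$. A neighbor $y$ of $x$ *approaches* a vertex $w$ if $d(w,y)=d(w,x)-1$.

**Definition 3.1 (Test Function & Potential).** For $x\in V$ and a finite non-empty set $A\subseteq V$ of *targets*, let
$$g_{x,A}(z)=\max_{w\in A}\big(d(w,x)-d(w,z)\big),\qquad \Phi(x,A)=\alpha(x)[g_{x,A}] .$$

Thus $\Phi(x,A)$ is the expected progress of one transition, measured against the most favorable target. If all targets are equally far from $x$, then $-g_{x,A}$ is the distance to $A$ up to a constant. The same function witnesses duality for the finite powerset functor in [BBKK14].

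We need three properties of the potential. First, it is bounded.

**Lemma 3.2 (Range).** We have $\Phi(x,A)\le\theta$. If $k$ distinct neighbors of $x$ each approach some element of $A$, then $\Phi(x,A)\ge2kp-\theta$.

The second property is the only place where a curvature bound is turned into an estimate.

**Lemma 3.3 (Step).** If a neighbor $y$ of $x$ approaches every element of $A$, then $\Phi(y,A)\le\Phi(x,A)-\kappa$.

Finally, giving up a direction has a fixed price. Put $c=2p$ if $G$ is bipartite and $c=p$ otherwise.

**Lemma 3.4 (Turn).** Let $\emptyset\ne A'\subseteq A$. Then $\Phi(x,A')\le\Phi(x,A)$. If some neighbor of $x$ approaches an element of $A$ but no element of $A'$, then $\Phi(x,A')\le\Phi(x,A)-c$.

**Example 3.5.** For the lazy walk on $\mathbb Z^2$ we have $p=1/8$. Let $A$ be the part of $S(0,r)$, $r\ge1$, in the closed positive quadrant. Two neighbors of $0$ approach elements of $A$ and two do not, so $\Phi(0,A)=0$. The only target not approached by $(1,0)$ is $(0,r)$, and $\Phi(0,\{(0,r)\})=-1/4=-c$.

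## 4 Volume Comparison and Polynomial Growth

We now formalize the guided tour of the introduction.

**Definition 4.1 (Itinerary).** A *state of height* $r$ is a pair $(x,A)$ with $\emptyset\ne A\subseteq S(x,r)$. For every state of positive height, fix a neighbor $y$ of $x$ that approaches at least one element of $A$. Let $A_1$ be the set of elements of $A$ that $y$ approaches, and let $A_2=A\setminus A_1$. The state has two kinds of successor:

- the *step* $(y,A_1)$, of height $r-1$;
- the *turn* $(x,A_2)$, of height $r$, which exists if $A_2\neq\emptyset$.

The *itinerary* of $w\in A$ is the word of steps and turns obtained by always passing to the successor that contains $w$, until height $0$ is reached.

Steps decrease the height and turns decrease the number of targets, so itineraries are finite.

**Proposition 4.2 (Few Turns).** Let $(x,A)$ be a state of height $r\ge1$.

1. If all its itineraries have at most $m$ turns, then $|A|\le\binom{r+m}{m}$.
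2. The number $j$ of turns in any of its itineraries satisfies
$$cj\le\Phi(x,A)+\theta-2p-\kappa(r-1).$$
3. If $\kappa\ge0$ and $j\ge1$, then also $pj\le\Phi(x,A)+\theta-3p$.

Applying this to a whole sphere gives our main result.

**Theorem 4.3 (Volume Comparison).** Let $\alpha$ be a walk of curvature at least $\kappa$, let $r\ge1$, and put
$$m=\left\lfloor\frac{2\theta-2p-\kappa(r-1)}{c}\right\rfloor .$$
For every $x\in V$, the sphere $S(x,r)$ is empty if $m<0$, and otherwise
$$|S(x,r)|\le\binom{r+m}{m}.$$

**Corollary 4.4 (Polynomial Growth).** If $G$ carries a non-negatively curved walk of degree $N$, then for all $x\in V$ and $r\ge0$,
$$|B(x,r)|\le\binom{r+M}{M}\le(r+1)^M,\qquad M=\lfloor2N\rfloor-1 .$$
In particular, one can take $M=2\Delta-1$ for a non-negatively curved simple random walk on a graph of maximum degree $\Delta$.

Please note that the walk need not be reversible or have any symmetry. For $\kappa<0$ the bound of Theorem 4.3 is exponential in $r$, with a rate that tends to $0$ as $\kappa/p$ does. For $\kappa>0$ it can be exact.

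**Example 4.5 (Hypercubes, revisited).** In Example 2.5 we have $\theta=1/2$ and $c=2p=\kappa=1/\Delta$. Hence $m=\Delta-r$, and Theorem 4.3 reads $|S(x,r)|\le\binom\Delta r$. This is an equality at every radius.

## 5 The Exponent of Growth

Corollary 4.4 allows the potential to start at its largest value $\theta$. For isotropic walks, a fixed fraction of all pairs of vertices start at potential at most $0$, and this halves the exponent.

In this section $\alpha$ is isotropic and non-negatively curved, and $N\le\Delta$ for an integer $\Delta\ge3$.

**Definition 5.1 (Good Pair).** For $o,w\in V$, let $n_\pm(o,w)$ be the number of neighbors of $o$ at distance $d(w,o)\pm1$ from $w$. The pair $(o,w)$ is *good* if $n_+(o,w)\ge n_-(o,w)$.

By isotropy, a pair is good exactly when $\Phi(o,\{w\})\le0$. We count good pairs from both ends.

**Lemma 5.2.** For all $w$ and $R$, at least $|B(w,R)|/(\Delta+1)$ vertices $o\in B(w,R)$ form a good pair $(o,w)$.

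**Lemma 5.3.** Let $D=\lfloor\Delta/2\rfloor$ if $G$ is bipartite and $D=\Delta-2$ otherwise. For all $o$ and $R$, at most $3^\Delta\binom{R+D}{D}$ vertices $w\in B(o,R)$ form a good pair $(o,w)$.

Curvature does not see long cycles, which lets us weaken the assumption of bipartiteness.

**Lemma 5.4 (Double Cover).** Suppose that $G$ is not bipartite but has no cycle of length $3$ or $5$. Then its bipartite double cover carries an isotropic, non-negatively curved walk of degree $N$.

**Theorem 5.5 (Exponent of Growth).** For all $x\in V$ and $r\ge0$,
$$|B(x,r)|\le36^\Delta\binom{r+D}{D}$$
holds with $D=\Delta-2$. If $G$ has no cycle of length $3$ or $5$, it holds with $D=\lfloor\Delta/2\rfloor$.

**Example 5.6 (Lattices, revisited).** For $D=\lfloor\Delta/2\rfloor$, the lattice $\mathbb Z^D$ has degree at most $\Delta$. Its ball of radius $r$ contains $\binom{r+D}{D}$ points with non-negative coordinates. So the second bound of Theorem 5.5 is optimal up to the factor $36^\Delta$, uniformly in $r$. For $\Delta\in\{3,4\}$ the two exponents agree, and the exponent is then optimal without any condition on cycles.

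## 6 Composing Liftings

The linearity of the expected value plays no essential role in Section 4. To illustrate this we compose $\mathcal D$ with the finite powerset functor $\mathcal P_{\mathit{fin}}$, which adds nondeterministic choice. The composite lifting is the Hausdorff distance $d_H^\downarrow$ induced by $d^\downarrow$.

**Theorem 6.1 (Probabilistic Automata).** Let $\alpha\colon V\to\mathcal P_{\mathit{fin}}\mathcal DV$ have non-empty values, and let $p,\theta>0$. Assume that every $P\in\alpha(x)$ is supported in $B(x,1)$ and satisfies $1-P(x)\le\theta$ and $P(y)\ge p$ for all $y\sim x$. If $d_H^\downarrow(\alpha(x),\alpha(y))\le1-\kappa$ for all $x\sim y$, then the conclusion of Theorem 4.3 holds. If $\kappa\ge0$, so does that of Corollary 4.4, with $N=\theta/p$.

The probabilistic layer cannot be dropped, as the next example shows.

**Example 6.2 (Finite Powerset Functor).** On any graph, the coalgebra $x\mapsto B(x,1)$ is nonexpansive for the Hausdorff lifting of $d$. This includes regular trees. Here the evaluation function is the maximum, which need not notice a lost direction, so Lemma 3.4 has no counterpart.

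## 7 Expansion & Displacement

In this section $G$ has maximum degree $\Delta$ and its lazy simple random walk is non-negatively curved. For $U\subseteq V$, let $\operatorname{vol}U$ be the sum of the degrees in $U$, and let $\partial U$ be the set of edges leaving $U$. The *conductance* $h$ of a finite graph is the minimum of $|\partial U|/\operatorname{vol}U$ over all non-empty $U$ with $\operatorname{vol}U\le\frac12\operatorname{vol}V$.

**Corollary 7.1 (Expansion).** If $G$ has $n<\infty$ vertices and $s:=(\log n)/\Delta\ge4$, then
$$\operatorname{diam}G\ge\tfrac15\,\Delta\,e^{s/2}\qquad\text{and}\qquad h\le50\,s\,e^{-s/2}.$$
In particular, a family of such graphs with conductance bounded away from $0$ has $\Delta=\Omega(\log n)$.

The last bound is optimal. Random Cayley graphs of $\mathbb Z_2^k$ with $O(\log n)$ generators are expanders [AR94], and they are non-negatively curved by Example 2.4.

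**Corollary 7.2 (Entropy & Displacement).** Let $(X_t)$ be the lazy simple random walk started at any vertex $x$. For $t\ge1$, the entropy of $X_t$ is at most $(2\Delta-1)\log(t+1)$, and
$$\mathbb E\,d(x,X_t)^2\le10\,\Delta\,t\log(t+1).$$

## 8 Related and Future Work

The curvature used here is due to Ollivier [Oll09]. Lin, Lu and Yau [LLY11] developed a variant for graphs. Ollivier's list of problems [Oll10] includes both the search for a Bishop–Gromov theorem and the question of Milman and Naor about non-negatively curved expanders.

Volume bounds under this curvature were given in [LLY11, Pae12, BRT18]. At curvature zero they are exponential in the radius. Salez [Sal22] ruled out expanders of bounded degree, and Münch and Salez [MS23] gave a nearly sharp quantitative version.

The closest work we know is that of Hutchcroft and Münch [HM25]. For finite graphs they bound the average of $\log|B(x,r)|$ over $x$ by $\exp(C_\Delta\sqrt{\log r})$, and the average squared displacement by $t\exp(C_\Delta\sqrt{\log t})$. They also treat unimodular random graphs. Corollaries 4.4 and 7.2 replace these bounds by $O(\Delta\log r)$ and $O(\Delta\,t\log t)$ at every vertex. Polynomial growth was known under different curvature conditions, of exponential curvature-dimension type [BHLLMY15]. We know of no earlier polynomial bound for Ollivier's curvature, although we cannot exclude recent independent work.

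Several ingredients are borrowed. The language of liftings and evaluation functions, and their composition in Section 6, come from [BBKK14]. For the distribution functor the inequality $d^\uparrow\le d^\downarrow$ is classical. Lemma 3.3 is an instance of the monotonicity behind the Laplacian comparison theorem of Münch and Wojciechowski [MW19]. Counting by a binary recursion in which one branch can be taken only a few times is familiar from the Sauer–Shelah lemma [Sau72, She72]. Our contribution is to apply the monotonicity to a shrinking set of targets, so that it bounds the number of turns, and to sharpen the result by counting good pairs.

Two questions remain open here. First, we bound the volume of balls but not the ratio $|B(x,2r)|/|B(x,r)|$. We therefore do not obtain volume doubling, which would be the full analogue of the Bishop–Gromov theorem. Second, for $\Delta\ge5$ and graphs with triangles or pentagons, we only place the optimal exponent between $\lfloor\Delta/2\rfloor$ and $\Delta-2$. We expect the lower value to be correct.

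## P Proofs

The subsections below carry the numbers of the sections they belong to. We use the following facts about $b_D(r)=\binom{r+D}{D}=\prod_{i=1}^D\frac{r+i}{i}$, for integers $D,k\ge1$ and $r\ge0$:
$$\sum_{s=0}^rb_{D-1}(s)=b_D(r),\qquad b_D(kr)\le k^Db_D(r),\qquad b_D(r)\le\min\Big\{(r+1)^D,\ \big(e(1+r/D)\big)^D\Big\}.\tag{1}$$

### P.3 Testing Sets of Targets à la Kantorovich

The function $g_{x,A}$ is a maximum of nonexpansive functions, so it is nonexpansive. It vanishes at $x$ and takes values in $\{-1,0,1\}$ on the neighbors of $x$. Its value at a neighbor is $1$ exactly when that neighbor approaches some element of $A$.

**Proof of Lemma 3.2.** The neighbors of $x$ have total mass at most $\theta$ under $\alpha(x)$, which gives the upper bound. Let $a$ be the mass of the neighbors at which $g_{x,A}$ equals $1$. Then $a\ge kp$, and the other neighbors have mass at most $\theta-a$. Hence
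$$\Phi(x,A)\ge a-(\theta-a)\ge2kp-\theta.\qquad\blacksquare$$

**Proof of Lemma 3.3.** Let $g=g_{x,A}$. Since $d(w,y)=d(w,x)-1$ for every $w\in A$, we have $g_{y,A}=g-1$. As $g$ is nonexpansive,
$$\alpha(y)[g]-\alpha(x)[g]\le d^\uparrow(\alpha(x),\alpha(y))\le d^\downarrow(\alpha(x),\alpha(y))\le1-\kappa .$$
Therefore $\Phi(y,A)=\alpha(y)[g]-1\le\alpha(x)[g]-\kappa=\Phi(x,A)-\kappa$. ∎

**Proof of Lemma 3.4.** We have $g_{x,A'}\le g_{x,A}$ pointwise, which gives the first claim. Let $y$ approach an element of $A$ but none of $A'$. Then $g_{x,A}(y)=1$ and $g_{x,A'}(y)\le0$. If $G$ is bipartite, adjacent vertices are never equally far from a target, so $g_{x,A'}(y)=-1$. Since $\alpha(x)(y)\ge p$, the two expected values differ by at least $c$. ∎

### P.4 Volume Comparison and Polynomial Growth

**Proof of Proposition 4.2.** (1) A state of height $0$ has the form $(w,\{w\})$. An itinerary determines the state it leads to, so distinct targets have distinct itineraries. Each itinerary has exactly $r$ steps and ends with a step. It is therefore determined by the numbers $a_1,\dots,a_r\ge0$, where $a_i$ counts the turns immediately preceding the $i$-th step. There are $\binom{r+m}{m}$ such tuples with sum at most $m$.

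(2) Consider a state $(x',A')$ of positive height, with chosen neighbor $y$ and partition $A'=A_1\cup A_2$. By Lemma 3.3 and the first part of Lemma 3.4, a step satisfies
$$\Phi(y,A_1)\le\Phi(x',A_1)-\kappa\le\Phi(x',A')-\kappa .$$
The vertex $y$ approaches an element of $A'$ but none of $A_2$. By the second part of Lemma 3.4, a turn satisfies
$$\Phi(x',A_2)\le\Phi(x',A')-c .$$

Now take the state just before the last step of an itinerary with $j$ turns. It is reached after $r-1$ steps and $j$ turns, so its potential is at most $\Phi(x,A)-\kappa(r-1)-cj$. It has height $1$, so some neighbor approaches a target. By Lemma 3.2 its potential is at least $2p-\theta$. Comparing the two bounds gives the claim.

(3) Take the state $(x',A')$ just before the last turn. Since $\kappa\ge0$ and $c\ge p$, its potential is at most $\Phi(x,A)-p(j-1)$. Its chosen neighbor $y$ approaches an element of $A_1$. The set $A_2$ is non-empty and the height is positive, so some neighbor of $x'$ approaches an element of $A_2$, and this neighbor is not $y$. By Lemma 3.2 with $k=2$, the potential is at least $4p-\theta$. Hence $pj\le\Phi(x,A)+\theta-3p$. ∎

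**Proof of Theorem 4.3.** Suppose that $A=S(x,r)$ is non-empty. By Lemma 3.2, $\Phi(x,A)\le\theta$. By Proposition 4.2(2), every itinerary of $(x,A)$ has at most $m$ turns, and in particular $m\ge0$. Proposition 4.2(1) gives the bound. ∎

**Proof of Corollary 4.4.** Apply Theorem 4.3 with $\kappa=0$. Since $c\ge p$ and $N\ge1$, we get $m\le\lfloor2N\rfloor-2=M-1$. Hence $|S(x,s)|\le b_{M-1}(s)$ for all $s\ge1$, and trivially for $s=0$. Summing over $s\le r$ and using (1) gives the claim. ∎

### P.5 The Exponent of Growth

**Proof of Lemma 5.2.** Consider the sum of $n_+(o,w)-n_-(o,w)$ over $o\in B(w,R)$. An edge between two consecutive spheres inside the ball contributes $+1$ at one end and $-1$ at the other. An edge within a sphere contributes nothing. So the sum equals the number of edges leaving $B(w,R)$, and is non-negative.

A good pair contributes at most $\Delta$, and every other pair contributes at most $-1$. Hence the other pairs are at most $\Delta$ times as numerous as the good ones. ∎

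**Proof of Lemma 5.3.** Fix $1\le s\le R$. Partition the vertices $w\in S(o,s)$ for which $(o,w)$ is good according to the vector
$$\big(d(w,o)-d(w,y)\big)_{y\sim o}\in\{-1,0,1\}^{\deg o}.$$
There are at most $3^\Delta$ classes. If $A$ is a class and $w\in A$, then $g_{o,A}$ and $g_{o,\{w\}}$ agree on $B(o,1)$. Hence $\Phi(o,A)=\Phi(o,\{w\})\le0$.

Let $j$ be the number of turns in an itinerary of $(o,A)$. We use Proposition 4.2 with $\kappa=0$.

- If $G$ is bipartite, part (2) gives $2pj\le\theta-2p$, so $j\le\lfloor\Delta/2\rfloor-1$.
- Otherwise, part (3) gives $j=0$ or $pj\le\theta-3p$, so $j\le\Delta-3$.

In both cases $j\le D-1$, and part (1) gives $|A|\le b_{D-1}(s)$. We sum over the classes and over $s$, and add one for $w=o$. By (1) the total is at most $3^\Delta b_D(R)$. ∎

**Proof of Lemma 5.4.** The double cover $\tilde G$ has vertex set $V\times\{0,1\}$, with $(x,i)\sim(y,1-i)$ whenever $x\sim y$. It is bipartite, and it is connected because $G$ is connected and not bipartite. The projection to $G$ maps each unit ball bijectively onto a unit ball. Transporting $\alpha$ along these bijections gives an isotropic walk $\tilde\alpha$ with the same $p$ and $\theta$.

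Let $\tilde x\sim\tilde y$ lie over $x\sim y$. Let $\tilde x'\in B(\tilde x,1)$ and $\tilde y'\in B(\tilde y,1)$ lie over $x'$ and $y'$. We claim that $\tilde d(\tilde x',\tilde y')\le d(x',y')$.

After omitting stationary moves, the sequence $x',x,y,y'$ is an edge sequence of some length $k\le3$, and it lifts to an edge sequence from $\tilde x'$ to $\tilde y'$. Let $\ell=d(x',y')\le k$. If $\ell$ and $k$ had different parity, $G$ would contain a closed edge sequence of odd length $k+\ell\le5$, and hence a cycle of length $3$ or $5$. So they have the same parity. A shortest path from $x'$ to $y'$ therefore lifts to a path from $\tilde x'$ to $\tilde y'$, which proves the claim.

Consequently every coupling of $\alpha(x)$ and $\alpha(y)$ lifts to a coupling of $\tilde\alpha(\tilde x)$ and $\tilde\alpha(\tilde y)$ of no greater cost. So $\tilde\alpha$ is non-negatively curved. ∎

**Proof of Theorem 5.5.** We first prove the bound with $D$ as in Lemma 5.3. Fix $x$ and write $V(R)=|B(x,R)|$. We count the good pairs $(o,w)$ with $w\in B(x,R)$ and $d(o,w)\le2R$ in two ways.

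For $w\in B(x,R)$ we have $B(w,2R)\supseteq B(x,R)$. By Lemma 5.2 there are thus at least $V(R)^2/(\Delta+1)$ such pairs. In every such pair, $o\in B(x,3R)$. By Lemma 5.3 there are thus at most $V(3R)\,3^\Delta b_D(2R)$ of them. With (1) we obtain
$$V(R)^2\le(\Delta+1)\,3^\Delta\,2^D\,b_D(R)\,V(3R).$$

Put $K=(\Delta+1)3^\Delta6^D$ and $v(R)=V(R)/\big(K\,b_D(R)\big)$. Then, using (1) again,
$$v(R)^2\le\frac{V(3R)}{K\,3^D\,b_D(R)}\le\frac{V(3R)}{K\,b_D(3R)}=v(3R).$$
By induction and Corollary 4.4, for all $i\ge0$,
$$v(R)^{2^i}\le v(3^iR)\le V(3^iR)\le(3^iR+1)^{2\Delta}.$$
The right-hand side grows at most exponentially in $i$, which forces $v(R)\le1$. Since $K\le2^\Delta3^\Delta6^\Delta=36^\Delta$, we get $V(R)\le36^\Delta b_D(R)$.

For $\Delta\ge3$ we have $\lfloor\Delta/2\rfloor\le\Delta-2$. So this proves the first assertion for all graphs, and the second for bipartite ones. If $G$ is not bipartite and has no cycle of length $3$ or $5$, we apply the bipartite case to the double cover from Lemma 5.4. The projection maps $B((x,0),r)$ onto $B(x,r)$, which completes the proof. ∎

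### P.6 Composing Liftings

**Proof of Theorem 6.1.** Define $\Phi(x,A)=\max_{P\in\alpha(x)}P[g_{x,A}]$. The inequalities of Lemmas 3.2 and 3.4 hold for each $P\in\alpha(x)$ by the proofs above, and they are preserved by taking the maximum over $P$.

For Lemma 3.3, let $g=g_{x,A}$ and let $Q\in\alpha(y)$ maximize $Q[g]$. By the bound on the Hausdorff distance, some $P\in\alpha(x)$ has $d^\downarrow(P,Q)\le1-\kappa$. Then
$$\Phi(y,A)=Q[g]-1\le P[g]-\kappa\le\Phi(x,A)-\kappa .$$
The proofs in P.4 use the potential only through these three lemmas, so they apply unchanged. ∎

### P.7 Expansion & Displacement

**Proof of Corollary 7.1.** Let $M=2\Delta-1$ and $\delta=\operatorname{diam}G$. By Corollary 4.4 and (1), $n\le\big(e(1+\delta/M)\big)^M$. Since $\Delta\le M\le2\Delta$ and $s\ge4$,
$$\delta\ge M\big(e^{(\log n)/M-1}-1\big)\ge\Delta\big(e^{s/2-1}-1\big)\ge\tfrac15\,\Delta\,e^{s/2}.$$

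For a vertex $x$, let $r$ be the least radius with $\operatorname{vol}B(x,r)>\frac12\operatorname{vol}V$. For $i<r$, every edge leaving $B(x,i)$ ends in $S(x,i+1)$, so $\operatorname{vol}B(x,i+1)\ge(1+h)\operatorname{vol}B(x,i)$. Hence $(1+h)^r\le\operatorname{vol}V\le n^2$. As $0<h\le1$, we have $\log(1+h)\ge h/2$, and so $r\le4(\log n)/h$.

Any two sets that each have more than half of the total volume intersect. Therefore $\delta\le8(\log n)/h$, and
$$h\le\frac{8\log n}{\delta}\le40\,s\,e^{-s/2}\le50\,s\,e^{-s/2}.$$
If $h$ is bounded away from $0$, this bounds $s$ from above, that is, $\Delta=\Omega(\log n)$. ∎

**Proof of Corollary 7.2.** The variable $X_t$ takes values in $B(x,t)$, which has at most $(t+1)^{2\Delta-1}$ elements by Corollary 4.4. This gives the entropy bound.

The Varopoulos–Carne inequality [Car85] states that a Markov chain which is reversible for a measure $\pi$, and moves by distance at most $1$ per transition, satisfies
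$$\Pr(X_t=y)\le2\sqrt{\pi(y)/\pi(x)}\;e^{-d(x,y)^2/(2t)} .$$
Here $\pi=\deg$. Summing over $y\in B(x,t)$, we obtain for all $u\ge0$
$$\Pr\big(d(x,X_t)^2\ge u\big)\le\min\big\{1,\ C_0\,e^{-u/(2t)}\big\},\qquad C_0=2\sqrt\Delta\,(t+1)^{2\Delta-1}.$$
Integrating over $u$ gives $\mathbb E\,d(x,X_t)^2\le2t(1+\log C_0)$. Finally, for $t\ge1$ we have $1+\log(2\sqrt\Delta)\le2\Delta\le3\Delta\log(t+1)$. Hence $1+\log C_0\le5\Delta\log(t+1)$, which proves the claim. ∎
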